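\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}

\title{Scaling limit and conformal covariance of the chemical distance\\ in supercritical long-range percolation with decay $|x|^{-2d}$}
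\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider long-range percolation on $\Z^d$ in which $x$ and $y$ are joined with probability asymptotic to $\beta|x-y|^{-2d}$. Graph distances in this model were previously understood when all nearest-neighbor edges are open. We determine them on the infinite cluster throughout the supercritical phase in dimensions $d\ge2$. If $\rho$ is the density of the infinite cluster, then distances grow like $n^\theta$, where $\theta$ is the exponent of the self-similar model with parameter $\beta\rho^2$. After division by exactly $n^\theta$, the distance converges to a constant multiple of a random metric which depends only on $d$ and $\beta\rho^2$. We also show that this metric is covariant under M\"obius transformations. The last two results hold in every dimension $d\geq1$ when the nearest-neighbor edges are open.
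\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $p:\Z^d\setminus\{0\}\to[0,1]$ satisfy $p(x)=p(-x)$. \emph{Long-range percolation} is the random graph $G$ on $\Z^d$ in which each pair $\{x,y\}$ is an edge with probability $p(x-y)$, independently of the other pairs. The study of its graph distance, or \emph{chemical distance}, goes back to \cite{BB,CGS}. Suppose $p(x)$ decays like $|x|^{-\alpha}$. On the infinite cluster of a supercritical model, distances are polylogarithmic for $d<\alpha<2d$ \cite{Bis} and linear for $\alpha>2d$ \cite{Ber,B-shape}. This paper is about the boundary case. We assume throughout that for some $\beta,\zeta>0$,
\begin{equation}\label{eq-kernel}
p(x)=\beta|x|^{-2d}\bigl(1+O(|x|^{-\zeta})\bigr),\qquad |x|\to\infty .
\end{equation}

The theory of this case has been developed for models in which all nearest-neighbor edges are open, above all for the \emph{self-similar model} recalled below. Ding and Sly \cite{DS} for $d=1$, and B\"aumler \cite{B-dist} for all $d$, showed that distances at scale $n$ are of order $n^\theta$ for an exponent $\theta=\theta(d,\beta)\in(0,1)$. This exponent is continuous and strictly decreasing in $\beta$ \cite{B-exp}. Ding, Fan and Huang \cite{DFH} proved that the distance in the self-similar model, divided by its median at scale $n$, converges to a unique, scale covariant random metric.

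To our knowledge, these works leave three questions open.
\begin{enumerate}
\item What happens on the infinite cluster of a general supercritical model? Here even the exponent has to be identified. Since it depends on $\beta$, it cannot be found by comparisons which lose a constant fraction of the long edges.
\item Is the median distance asymptotic to a constant times $n^\theta$, or is there a slowly varying correction?
\item The measure $|x-y|^{-2d}\,dx\,dy$ is M\"obius invariant. Is the limiting metric M\"obius covariant?
\end{enumerate}
We answer all three, the first for $d\ge2$. A long edge is useful only if both of its endpoints are attached to the infinite cluster, so the effective parameter is $\beta\rho^2$, where $\rho$ is the density of that cluster. The same combination governs the discontinuity theorem of Aizenman and Newman in dimension one \cite{AN}.

Our strategy comes from the proof by Gwynne and Miller \cite{GM-conf} that the Liouville quantum gravity metric is conformally covariant. One first shows that two metrics built from the same randomness are bi-Lipschitz equivalent. One then covers geodesics by small regions where the comparison is better, and so improves the optimal constant. A related scheme proves uniqueness in \cite{GM-uniq}. It was carried over to long-range percolation in \cite{DFH}, to which we owe the idea of adding edges so as to force a geodesic through a shortcut. We replace the counting argument used there by a first moment computation, and our proofs do not use the results of \cite{DFH}.

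\subsection{Main results}

An \emph{edge} in $\R^d$ is an unordered pair of distinct points, and its \emph{length} is the Euclidean distance between them. For $b>0$, let $\cE$ be the Poisson process of edges for which the expected number of edges between disjoint sets $A,A'$ is $b\int_A\int_{A'}|x-y|^{-2d}\,dx\,dy$. Write $\cE_{<s}$ and $\cE_{\ge s}$ for its edges of length less than $s$ and at least $s$.

For $r\in2^{\Z}$, an \emph{$r$-cube} is a set $r(z+[0,1)^d)$ with $z\in\Z^d$. For $s\in(0,\infty]$, let $H_r^s$ be the graph whose vertices are the $r$-cubes, two of which are adjacent if they are joined by an edge of $\cE_{<s}$. Cubes which touch are a.s.\ adjacent. We omit the superscript when $s=\infty$. The graph $H_1$ is the self-similar model, and $H_r$ is a scaled copy of it. With $\theta=\theta(d,b)$ as in Theorem~\ref{thm-input} below, let $d_r^s(x,y)$ be $r^\theta$ times the distance in $H_r^s$ between the cubes containing $x$ and $y$.

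\begin{thm}\label{thm-limit}
For each $s\in(0,\infty]$, the functions $d_r^s$ converge in probability as $r\to0$, uniformly on compact sets, to a continuous pseudometric $D^s_\cE$. The limit $D_\cE:=D_\cE^\infty$ satisfies $D_\cE(x,y)>0$ a.s.\ for fixed $x\ne y$.
\end{thm}

Up to a constant, $D_\cE$ is the metric of \cite{DFH}. The new point in Theorem~\ref{thm-limit} is that the normalization is a pure power.

We consider models $G$ which satisfy \eqref{eq-kernel} and one of the following conditions.
\begin{enumerate}[(A)]
\item $d\ge1$ and all nearest-neighbor edges are open.
\item $d\ge2$, $p<1$, $p$ is invariant under the symmetries of $\Z^d$, and $G$ is \emph{supercritical}: for some $\lambda<1$, the model with probabilities $1-(1-p)^\lambda$ has an infinite cluster.
\end{enumerate}
The infinite cluster is unique \cite{AKN}. Let $\rho$ be the probability that it contains $0$. Let $G^t$ be the subgraph of edges shorter than $t$. For a large constant $R$, the graph $G^R$ already has a unique infinite cluster $\cB$, which we call the \emph{backbone} (Section~\ref{sec-backbone}). Let $\pi(x)$ be the vertex of $\cB$ closest to $x\in\R^d$ in the sup norm, with ties broken lexicographically, and set
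\[
d_G^t(x,y):=\dist_{G^t}(\pi(x),\pi(y)),\qquad d_G:=d_G^\infty .
\]
We project to the backbone because a few vertices of the infinite cluster hang from the end of a macroscopic edge, and their position says nothing about their distances to other points.

\begin{thm}\label{thm-main}
Assume \eqref{eq-kernel} and either (A) or (B). Let $b=\beta\rho^2$ and $\theta=\theta(d,b)$. There are a constant $\fc\in(0,\infty)$ and a coupling of $G$ with $\cE$ such that
\begin{equation}\label{eq-main}
n^{-\theta}\sup_{|x|,|y|\le n}\bigl|d_G(x,y)-\fc D_\cE(x,y)\bigr|\to0\quad\text{in probability as }n\to\infty .
\end{equation}
Consequently $n^{-\theta}d_G(n\cdot,n\cdot)\to\fc D_\cE$ in law, uniformly on compact sets. If $[x]$ is the vertex of the infinite cluster of $G$ closest to $x$, then $|x|^{-\theta}\dist_G([0],[x])\to\fc D_\cE(0,e_1)$ in law as $|x|\to\infty$ in $\Z^d$.
\end{thm}

We do not treat critical models, or one-dimensional models in which nearest-neighbor edges can be closed.

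To state the covariance, we need to multiply $D_\cE$ by a conformal factor. Let $U\subset\R^d$ be open and let $f:U\to(0,\infty)$ be continuous. A \emph{link} consists of points $u,v$, an open ball $B$ with $\overline B\subset U$, and $s\in2^\Z$, such that $D_\cE^s(u,v)<D_\cE^s(u,B^c)$. Its \emph{cost} is $D^s_\cE(u,v)\sup_Bf$. Let $(f\cdot D_\cE)(x,y;U)$ be the infimum of the total cost of finite sequences of links from $x$ to $y$, in which consecutive links either share an endpoint or are joined by an edge of $\cE$. For $f\equiv1$ this is the internal metric $D_\cE(x,y;U)$.

A M\"obius transformation $\phi$ satisfies $|\phi(x)-\phi(y)|^2=|\phi'(x)||\phi'(y)||x-y|^2$, where $|\phi'|$ is the operator norm of the derivative. Hence $\phi\cE$ has the same law as $\cE$.

\begin{thm}\label{thm-mobius}
Let $\phi$ be a M\"obius transformation of $\R^d\cup\{\infty\}$ and let $U\subset\R^d$ be an open set on which $\phi$ is finite. Almost surely,
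\[
D_{\phi\cE}\bigl(\phi(x),\phi(y);\phi(U)\bigr)=\bigl(|\phi'|^\theta\cdot D_\cE\bigr)(x,y;U),\qquad\forall x,y\in U .
\]
\end{thm}

\subsection{Outline}

In \textbf{Section~\ref{sec-animals}} we show that no connected set in $H_1$ can visit rare cubes often. This takes the place of the independence across annuli used in \cite{GM-conf}.

In \textbf{Section~\ref{sec-compare}} we match the useful edges of $G$ with the edges of $\cE$, one scale at a time. At scale $\ell$ the matching fails with probability a negative power of $\ell$. By Section~\ref{sec-animals}, the cost of repairing the failures along a path is summable over scales. This identifies the exponent and shows that $d_G$ and $d_1$ are comparable at large scales.

In \textbf{Section~\ref{sec-unique}} we show that any two subsequential limits are proportional. If the optimal bi-Lipschitz constants were different, there would be shortcuts at every small scale. Adding two edges forces a geodesic through a shortcut. The Mecke formula then shows that geodesics spend a positive fraction of their length in shortcuts, which improves the optimal constant.

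In \textbf{Section~\ref{sec-proofs}} we prove the theorems. Both the pure power normalization and the M\"obius covariance come from passing an accurate comparison from one small scale to the macroscopic scale, with no loss in the constant.

\subsection{Basic notation}

Side lengths of cubes and length cutoffs are powers of $2$ unless stated otherwise. We write $KQ$ for the cube concentric with $Q$ and $K$ times as large, and $\Lambda_N=[-N,N]^d$. We identify $1$-cubes with points of $\Z^d$. For $S\subset\Z^d$, $S^{(\ell)}$ is the set of $\ell$-cubes which meet $S$. The number of steps of a path $P$ is $|P|$. Constants $c,C$ may depend on the model and change from line to line. ``With high probability'' means with probability tending to $1$.

We use the following consequence of Lusin's theorem.
\begin{itemize}
\item[(L)] Let $X_n$ and $X$ have the same law and let $F$ be a measurable map between Polish spaces. If $X_n\to X$ in probability, then $F(X_n)\to F(X)$ in probability. If $(X_n,Y_n)\to(X,Y)$ in law, then $(X_n,F(X_n),Y_n)\to(X,F(X),Y)$ in law.
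\end{itemize}

\section{Connected sets in the self-similar model}\label{sec-animals}

We use two results of B\"aumler. The first is the tail bound for diameters in \cite{B-dist}, and the second is the two-point estimate in \cite{B-growth}.

\begin{thm}[\cite{B-dist,B-growth}]\label{thm-input}
For each $d\geq1$ and $b>0$ there is $\theta\in(0,1)$ with the following properties.
\begin{enumerate}[(i)]
\item If $\Delta_n$ is the diameter of the subgraph of $H_1$ induced on $[0,n)^d$, then $\sup_n\E[\exp(\lambda n^{-\theta}\Delta_n)]<\infty$ for every $\lambda>0$.
\item $\P[\dist_{H_1}(0,z)\le k]\le Ck^{2d/\theta}|z|^{-2d}$ for all $k\ge1$ and $z\ne0$.
\end{enumerate}
\end{thm}

The event that an $\ell$-cube has diameter at most $C\ell^\theta$ is increasing and has probability at least $1/2$. So Harris' inequality and (ii) give, for every $\ell$-cube $Q$ with $\ell\ge1$ and every $t>0$,
\begin{equation}\label{eq-set}
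\P\bigl[\dist_{H_1}(Q,Q+\ell z)\le t\ell^\theta\bigr]\le C_t(1+|z|)^{-2d},\qquad z\in\Z^d .
\end{equation}
For an $r$-cube $Q$, let $W_Q$ be the $\liminf$ as $\ep\to0$ of $(\ep/r)^\theta$ times the diameter of the subgraph of $H_\ep$ induced on $Q$. The $W_Q$ are i.i.d.\ for each $r$, and their law does not depend on $r$. By (i) and Fatou's lemma they have all exponential moments.

\subsection{The number of cubes visited}

\begin{lem}\label{lem-volume}
Let $Q_0$ be an $\ell$-cube, $\ell\ge1$, and let $\sigma\ge1$. With probability at least $1-Ce^{-\sigma}$, every finite $H_1$-connected set $S$ which meets $Q_0$ satisfies $|S^{(\ell)}|\le C(|S|\ell^{-\theta}+\sigma)$.
\end{lem}

\begin{proof}
Let $K$ be a large power of $2$ and let $t=\lceil\ell^\theta\rceil$. The set $S$ contains at least $(2K)^{-d}|S^{(\ell)}|$ vertices at mutual distance at least $K\ell$. So it suffices to bound by $e^{-k}$, for $k\ge3$, the probability that some connected $S$ meeting $Q_0$ has at most $kt$ vertices and contains $k$ such vertices. Call them terminals.

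Take a tree in $S$ spanning the terminals and a root in $Q_0$. Cut it at the root, the terminals and the branch points, and then cut the resulting paths every $t$ steps. This gives an abstract tree with at most $3k$ branches, realized by edge-disjoint paths with at most $t$ steps each. Call a branch long if its endpoints are at distance at least $K\ell/100$, and delete the $j$ long branches. A remaining component with $i\ge2$ terminals has at least $50i$ branches, as one sees by walking around it. Hence $k\le j+1+3k/50$, so $j\ge k/2$.

Now sum over the abstract tree, the set of long branches, and the $\ell$-cubes containing the nodes. By the van den Berg--Kesten inequality and \eqref{eq-set}, each branch contributes a factor at most $C$, and each long branch a factor at most $CK^{-d}$. The total is at most $C^kK^{-dk/2}$, which is less than $e^{-k}$ for large $K$.
\end{proof}

\subsection{Sums of weights}

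The next lemma is in the spirit of the theory of greedy lattice animals \cite{CGGK}. The weights may depend on $\cE$.

\begin{lem}\label{lem-weights}
Let $(X_Q)$ be nonnegative random variables indexed by the $r$-cubes, with $\E\exp(\sum_{Q\in A}X_Q)\le e^{K|A|}$ for every finite $A$. Fix $Q_0$. With probability at least $1-e^{-\sigma}$, every finite $H_r$-connected set $A\ni Q_0$ satisfies $\sum_{Q\in A}X_Q\le C(K+1)|A|+3\sigma$.
\end{lem}

\begin{proof}
For a fixed tree $\mathcal T$ on a set $A$ of $k$ cubes, H\"older's inequality gives
\[
\P\Bigl[\mathcal T\subset H_r,\ \sum_{Q\in A}X_Q>t\Bigr]\le\P[\mathcal T\subset H_r]^{2/3}e^{(Kk-t)/3}.
\]
The edges of $H_r$ are independent and $\sum_z(1+|z|)^{-4d/3}<\infty$. So the sum of $\P[\mathcal T\subset H_r]^{2/3}$ over such trees containing $Q_0$ is at most $C^k$. Take $t=C(K+1)k+3\sigma$ and sum over $k$.
\end{proof}

Fix a large $M=M(d)$. A family $(X_Q)$ indexed by the cubes of one size is \emph{decoupled} if, for finite $A$ and $f_Q\ge0$,
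\[
\E\prod_{Q\in A}f_Q(X_Q)\le\prod_{Q\in A}\E\bigl[f_Q(X_Q)^M\bigr]^{1/M}.
\]
By H\"older's inequality, this holds if variables at mutual distance at least $100$ side lengths are independent. By Finner's inequality \cite{Fin}, it also holds if the $X_Q$ are functions of independent variables, each of which is used by at most $M$ cubes. In particular, $X_Q$ may depend on all edges with an endpoint near $Q$, however long they are. A random set of cubes is decoupled if its indicator is.

\begin{lem}\label{lem-bad}
Let $W_{3Q}:=\sum_{Q'\subset3Q}W_{Q'}$, the sum over cubes of the same size as $Q$. For each $\kappa>0$ there is $\fp>0$ with the following property. Suppose the set of \emph{bad} $r$-cubes is decoupled and each cube is bad with probability at most $\fp$. Then with probability at least $1-2e^{-\sigma}$, every finite $H_r$-connected set $A\ni Q_0$ satisfies
\[
\sum_{Q\in A,\ Q\text{ bad}}(1+W_{3Q})\le\kappa|A|+C\sigma .
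\]
\end{lem}

\begin{proof}
Each summand is at most $(K+1)\one_{Q\text{ bad}}+W_{3Q}\one_{W_{3Q}>K}$. Apply Lemma~\ref{lem-weights} to $\lambda$ times each of these two terms. Choose $\lambda$ large, then $K$ large, then $\fp$ small, so that both exponential moments are at most $e^{|A|}$.
\end{proof}

For Section~\ref{sec-compare} we need a polynomial gain.

\begin{lem}\label{lem-repair}
Suppose that for each $\ell\ge\ell_0$ we have a decoupled family $w_Q\ge0$ indexed by the $\ell$-cubes, and that for some $\alpha>0$ and every $q\ge1$, $\E[(\ell^{-\theta}w_Q)^q]\le C_q\ell^{-\alpha}$. With high probability as $N\to\infty$, for every $H_1$-connected $S\subset\Lambda_N$ and every $L\ge\ell_0$,
\begin{equation}\label{eq-repair}
\sum_{L\le\ell\le N}\ \sum_{Q\in S^{(\ell)}}w_Q\le CL^{-c}|S|+N^{\theta-c}.
\end{equation}
\end{lem}

\begin{proof}
First consider a decoupled set of $\ell$-cubes, each present with probability at most $\fp\le1$. Choose $\ell'\ge\ell$ with $(\ell'/\ell)^d\fp\in[1,2^d]$. Apply Lemma~\ref{lem-weights} to the number of these cubes inside each $\ell'$-cube, and Lemma~\ref{lem-volume} at scale $\ell'$, both with $\sigma=\log^2N$. Outside an event of superpolynomially small probability, every $S$ as above meets at most
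\begin{equation}\label{eq-rare}
C\bigl(\fp^{\theta/d}|S|\ell^{-\theta}+\log^2N\bigr)
\end{equation}
of these cubes.

Fix a small $\delta>0$ and put $X_Q=\ell^{-\theta}w_Q$. With high probability, $X_Q\le N^{\delta\theta/4}$ for all cubes meeting $\Lambda_N$ with $\ell\le N$. For $t\ge\ell^{-\alpha/2}$ we have $\P[X_Q>t]\le C\ell^{-\alpha/2}(1\wedge t^{-2d/\theta})$. Apply \eqref{eq-rare} to $\{X_Q>t\}$ for each such $t\in2^\Z$, and Lemma~\ref{lem-volume} to the cubes where $X_Q$ is smaller. This gives
\[
\sum_{Q\in S^{(\ell)}}w_Q\le C\ell^{-\alpha\theta/(2d)}|S|+C\ell^\theta N^{\delta\theta/4}\log^2N .
\]
Sum this over $L\le\ell\le N^{1-\delta}$. For $N^{1-\delta}<\ell\le N$, the sum of $w_Q$ over \emph{all} cubes meeting $\Lambda_N$ has mean at most $CN^{d\delta+\theta-\alpha(1-\delta)}$. For small $\delta$, Markov's inequality concludes the proof.
\end{proof}

\section{Comparison of $G$ with the self-similar model}\label{sec-compare}

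Let $b=\beta\rho^2$. We will define below a class of \emph{proper} paths in $G$. It contains every self-avoiding path between backbone vertices and is closed under taking subpaths. The goal of this section is the following.

\begin{prop}\label{prop-compare}
One can couple $G$ with $\cE$ so that the following holds with high probability as $N\to\infty$, for all cutoffs $t\in[N^{1-c},\infty]$.
\begin{enumerate}
\item If $P\subset\Lambda_N$ is a path in $H_1^t$ from $x$ to $y$, then $d_G^t(x,y)\le C|P|+N^{\theta-c}$.
\item The vertices of any proper path $P\subset\Lambda_N$ in $G^t$ lie in an $H_1^t$-connected set $S\subset\Lambda_{CN}$ with $|S|\le C|P|+N^{\theta-c}$.
\item If such a proper path has Euclidean diameter at least $N^{1-c}$, then each of its vertices is joined to $\cB$ by a path in $G^t$ with at most $N^{\theta-c}$ steps and Euclidean diameter at most $N^{1-c}$. For each of its edges of length at least $N^{1-c}$, there is an edge of $\cE_{<t}$ whose endpoints are within $N^{1-c}$ of those of that edge.
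\end{enumerate}
Moreover, for large $s$, the pair $(G^s,\cE_{<s})$ is independent of $\cE_{\ge s}$ and has range of dependence at most $10s$, and the law of $(G,\cE_{<s})$ is invariant under translations by $s\Z^d$.
\end{prop}

\subsection{The backbone}\label{sec-backbone}

For an $\ell$-cube $Q$, let $U(Q)$ be the event that $G^R$ has a path in $Q$ of Euclidean diameter at least $\ell/4$, and that any two paths of $G^R$ in $5Q$ of diameter at least $\ell/10$ are connected by $G^R$ inside $7Q$. The only input we need about $G$, besides \eqref{eq-kernel}, is that for some $R$,
\begin{equation}\label{eq-backbone}
\P[U(Q)]\ge1-Ce^{-\ell^c}.
\end{equation}
Under (A) this is trivial. Under (B), B\"aumler's truncation theorem \cite{B-shape} states that a supercritical symmetric model in dimension $d\ge2$ with $p(x)=O(|x|^{-2d})$ remains supercritical when all edges longer than a sufficiently large constant are removed. Then \eqref{eq-backbone} is the standard local uniqueness estimate for supercritical finite-range percolation, which follows from the Grimmett--Marstrand theorem \cite{GrM,Pis}; see also \cite{B-shape,CMT}.

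By Borel--Cantelli, \eqref{eq-backbone} implies that $G^R$ has a unique infinite cluster $\cB$. Suppose $\ell$ is large and $U$ holds for $Q$ and for all larger cubes containing it. Then the paths in the definition of $U(Q)$ belong to $\cB$, and
\begin{equation}\label{eq-local-cost}
d_G^R(z,z')\le(7\ell)^d\qquad\text{for }z\in Q,\ |z-z'|\le\ell/10 .
\end{equation}

\begin{lem}\label{lem-attach}
Fix $\delta>0$ and let $j,t\ge N^\delta$. With probability at least $1-Ce^{-N^c}$, every vertex of a $G^t$-connected subset of $\Lambda_N$ with at least $j$ vertices is within $j$ steps of $\cB$ in $G^t$.
\end{lem}

\begin{proof}
Let $R_1\ge R$ be such that $p(x)\ge c|x|^{-2d}$ for $|x|\ge R_1$, and let $h=N^{\delta/(4d)}$. By \eqref{eq-backbone}, we may assume that each vertex of $\Lambda_N$ has a backbone vertex at a distance in $[R_1,h]$. Condition on $G^R$ and on the edges with both endpoints outside $\cB$.

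Let $\mathcal K$ be the $G^t$-cluster of a vertex $u$ in $\Lambda_N\setminus\cB$. If $|\mathcal K|<j$ and $u$ lies in a set as in the statement, then $\mathcal K$ is adjacent to $\cB$ and we are done. Otherwise, there are $j$ vertices of $\mathcal K$ within $j-1$ steps of $u$. Each is joined to $\cB$ by an edge of length at most $h$ with conditional probability at least $ch^{-2d}$, independently. All of these attempts fail with probability at most $\exp(-cN^{\delta/2})$. Take a union bound over $u$.
\end{proof}

\subsection{The coupling}

An edge has \emph{class} $\ell$ if its length is in $[\ell,2\ell)$. Fix a large $\ell_0$. For $\ell\ge\ell_0$, let $m$ be the largest power of $2$ which is at most $\ell^{\theta/2}$, and let $a=\lceil m^{1/4}\rceil$. We call the $m$-cubes \emph{cells}. All of the following notions refer to the scale $\ell$.

A vertex $u$ is \emph{anchored} if its cluster $\mathcal K(u)$ in $G^a$ has at least $a$ vertices. This is determined by $G^a$ within distance $a^2$ of $u$. Under (A), every vertex is anchored. Under (B), given $G^a$, a cluster with fewer than $a$ vertices is incident to an edge of length at least $a$ with probability at most $Ca^{1-d}\le C/a$. Together with Lemma~\ref{lem-attach}, this gives
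\begin{equation}\label{eq-density}
|\P[u\text{ is anchored}]-\rho|\le C/a .
\end{equation}
An edge of $G$ of class $\ell$ is \emph{anchored} if both of its endpoints are. It is a \emph{dead end} if it has an unanchored endpoint $u$ and is the only edge of length at least $a$ incident to $\mathcal K(u)$. A path is \emph{proper} if it is self-avoiding and uses no dead end of any class. Since such a cluster $\mathcal K(u)$ contains no backbone vertex, self-avoiding paths between backbone vertices are proper.

We sample $\cE_{<\ell_0}$ independently of $G$, and then construct the classes $\ell\ge\ell_0$ in increasing order. Let $\mathcal F_\ell=\sigma(G^\ell,\cE_{<\ell})$. For a pair of cells, let $X$ be the number of anchored edges of class $\ell$ between them. Given $\mathcal F_\ell$, this is a sum of independent Bernoulli variables, with mean $\mu$, say. Let $\nu$ be the expected number of edges of $\cE$ of class $\ell$ between the two cells. Using fresh randomness for each pair, sample $Y$ from $X$ through the maximal coupling of the conditional law of $X$ with the Poisson law of mean $\nu$. Then
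\[
\P[X\ne Y\mid\mathcal F_\ell]\le|\mu-\nu|+\mu^2 .
\]
Place $Y$ independent edges of class $\ell$ between the two cells, according to the normalized intensity of $\cE$.

Given $\mathcal F_\ell$, the edges just placed form a Poisson process with the correct deterministic intensity. So $\cE$ has the right law, and the last sentence of Proposition~\ref{prop-compare} holds by construction.

An $\ell$-cube $Q$ is \emph{defective} if $X\ne Y$ for some pair of cells one of which lies in $Q$, or if some edge of $G$ of class $\ell$ with an endpoint in $Q$ is neither anchored nor a dead end. If $Q$ is not defective, then every edge of $\cE$ of class $\ell$ at $Q$ has a \emph{partner}, meaning an anchored edge of $G$ of class $\ell$ between the same two cells. Conversely, every edge of $G$ of class $\ell$ at $Q$ which is not a dead end has a partner in $\cE$.

\begin{lem}\label{lem-defect}
An $\ell$-cube is defective with probability at most $C\ell^{-c}$.
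\end{lem}

\begin{proof}
There are $O((\ell/m)^{2d})$ relevant pairs of cells, and $\mu,\nu\le C(m/\ell)^{2d}$ for each. A fraction $O(m/\ell)$ of them straddle the length $\ell$ or $2\ell$. For the others, \eqref{eq-kernel} gives
\[
\mu=\nu\,\frac{\rho_1\rho_2}{\rho^2}\bigl(1+O(\ell^{-\zeta}+m/\ell)\bigr),
\]
where $\rho_1,\rho_2$ are the proportions of anchored vertices in the two cells. By \eqref{eq-density} and a variance bound, $\E|\rho_i-\rho|\le C/a+C(a^2/m)^{d/2}$. Summing over pairs bounds the first kind of defect. For the second kind, the expected number of edges of class $\ell$ at $Q$ is bounded. Given that one of them is present, it is neither anchored nor a dead end with probability at most $C/a$, by the estimate before \eqref{eq-density}.
\end{proof}

Call $Q$ \emph{sound} if $U(Q)$ holds and every anchored vertex of $Q$ is within $a$ steps in $G^a$ of a vertex whose $G^R$-cluster has diameter at least $\ell$. This is a local event. By \eqref{eq-backbone} and Lemma~\ref{lem-attach}, it fails with probability at most $Ce^{-\ell^c}$. Let $\rad(z)$ be the smallest $\ell\ge\ell_0$ such that all cubes of side at least $\ell$ containing $z$ are sound. If $z\in Q$ and $\ell\ge\rad(z)$, then \eqref{eq-local-cost} holds and every anchored vertex of $Q$ is within $a$ steps of $\cB$ in $G^a$.

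\subsection{Converting paths}

\begin{proof}[Proof of Proposition~\ref{prop-compare}]
\emph{Step 1: weights.} For an $\ell$-cube $Q$, let $n_Q$ be the number of edges of class $\ell$ of $G$ and $\cE$ with an endpoint in $Q$. It has bounded moments of all orders. Divide $5Q$ into a bounded number of cubes of Euclidean diameter less than $\ell$. Let $\Delta_Q$ be the sum, over these cubes, of one plus the diameter of the induced subgraph of $H_1$. Any two vertices of $5Q$ are joined in $H_1^\ell$ by a path in $5Q$ with at most $\Delta_Q$ steps. Set
\[
w_Q:=n_Q\bigl(Cm+\Delta_Q\one_{Q\text{ defective}}\bigr)+C\ell^{2d+1}\one_{Q\text{ not sound}} .
\]
This family is decoupled. By Theorem~\ref{thm-input}(i), Lemma~\ref{lem-defect} and the Cauchy--Schwarz inequality, it satisfies the hypothesis of Lemma~\ref{lem-repair}. We work on the event of that lemma, with $CN$ in place of $N$. Fix $L_0\ge\ell_0$ so that the factor $CL_0^{-c}$ in \eqref{eq-repair} is at most $1/2$. We also assume, as we may, that $\rad(z)\le N^\delta$ on $\Lambda_{CN}$, for a small $\delta>0$.

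\medskip\noindent\emph{Step 2: assertion 2.} Replace each edge of $P$ shorter than $L_0$ by a lattice path. Consider an edge of class $\ell\ge L_0$ starting in the $\ell$-cube $Q$. If $Q$ is not defective, replace it by its partner, together with lattice paths inside the two cells. Otherwise, replace it by a path of $H_1^\ell$ with at most $\Delta_Q$ steps. The resulting set $S$ is $H_1^t$-connected and contains the vertices of $P$. By \eqref{eq-repair},
\[
|S|\le1+dL_0|P|+\sum_{\ell\ge L_0}\sum_{Q\in S^{(\ell)}}w_Q\le1+dL_0|P|+\tfrac12|S|+CN^{\theta-c}.
\]

\noindent\emph{Step 3: assertion 1.} Realize each edge of $H_1$ by an edge of $\cE$ of the smallest possible class, counting edges between touching cubes as shorter than $\ell_0$. Start with $S=P$. Process the edges of class at least $L_0$, each one once, from the largest class downward. Let the current edge have class $\ell$ and join $z\in Q$ to $z'$.
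\begin{enumerate}[(a)]
\item If $\ell<\rad(z)$ or $\ell<\rad(z')$, add to $S$ a lattice path from $z$ to $z'$.
\item Otherwise, if $Q$ is defective, add a path of $H_1^\ell$ from $z$ to $z'$ with at most $\Delta_Q$ steps. Its edges will be processed later.
\item Otherwise, the partner of the edge gives a path in $G^t$ with at most $2a+1$ steps between two backbone vertices within distance $Cm$ of $z$ and $z'$. Call this path a \emph{connector}. Add lattice paths from $z$ and $z'$ to its ends.
\end{enumerate}
The final set $S$ is $H_1$-connected and lies in $\Lambda_{CN}$. If $\ell<\rad(z)$, charge the path in (a) to the unsound cube of side $\ell'=\rad(z)/2$ containing $z$. At most $C(\ell')^{2d}$ paths, each with at most $C\ell'$ steps, are charged to this cube. So the number of added vertices is at most $\sum_{\ell\ge L_0}\sum_{Q\in S^{(\ell)}}w_Q$, and \eqref{eq-repair} gives $|S|\le2|P|+CN^{\theta-c}$.

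By construction, one can travel from $x$ to $y$ within $S$ using only connectors and jumps of length at most $2L_0$, without repeating a vertex. By \eqref{eq-local-cost}, a jump from $z$ costs at most $C(L_0\vee\rad(z))^d$ in $d_G^t$. Both $\sum_{z\in S}\rad(z)^d$ and the total length of the connectors are at most $C|S|+C\sum_{\ell\ge\ell_0}\sum_{Q\in S^{(\ell)}}w_Q$. Another application of \eqref{eq-repair} proves assertion 1.

\medskip\noindent\emph{Step 4: assertion 3.} Let $t_0$ be a power of $2$ comparable to $N^{1-\delta}$ and let $j=\lceil N^{\delta/2}\rceil$. If $\delta$ is small, then by Lemma~\ref{lem-defect}, with high probability no cube of side at least $t_0$ meeting $\Lambda_N$ is defective. So each edge of $P$ of length at least $t_0$ is anchored and has a partner.

Let $u$ be a vertex of $P$, and consider the maximal subpath through $u$ whose edges are shorter than $t_0$. If it has at least $j$ vertices, apply Lemma~\ref{lem-attach} with $j$ and $t_0$. If not, its diameter is less than $jt_0$, so it is not all of $P$. It therefore ends at an anchored edge, whose endpoint is within $a$ steps of $\cB$ in $G^a$. In both cases we reach $\cB$ in at most $j+a$ steps, moving a distance at most $jt_0+a^2$, where $a\le CN^{\theta/8}$. Decreasing $c$ finishes the proof.
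\end{proof}

\section{Subsequential limits are proportional}\label{sec-unique}

\subsection{Admissible pairs}

Given a pseudometric $D$ and a set $F$ of edges, a \emph{route} from $x$ to $y$ is a sequence of \emph{segments} $(u_1,v_1),\dots,(u_k,v_k)$ with $u_1=x$ and $v_k=y$, such that the pairs $\{v_i,u_{i+1}\}$ are distinct edges of $F$. The \emph{gluing} of $D$ along $F$ is the infimum of $\sum_iD(u_i,v_i)$ over routes.

\begin{defn}
A family $(D^s)$ of random continuous pseudometrics on $\R^d$, indexed by $s\in2^\Z\cup\{\infty\}$ and coupled with $\cE$, is \emph{admissible} if the following hold a.s. We write $D=D^\infty$.
\begin{enumerate}[I.]
\item \textbf{Midpoints.} For all $s,x,y$ there is $z$ with $D^s(x,z)=D^s(z,y)=D^s(x,y)/2$.
\item \textbf{Gluing.} For $s'<s$, $D^s$ is the gluing of $D^{s'}$ along the edges of $\cE$ with length in $[s',s)$.
\item \textbf{Comparison.} There is a deterministic $C_0$ such that for each $s$, as $r\to0$ and uniformly on compact sets, $C_0^{-1}d_r^s-o(1)\le D^s\le C_0d_r^s+o(1)$.
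\end{enumerate}
Two admissible families $D,\wt D$ form an \emph{admissible pair} if they also satisfy the following.
\begin{enumerate}[I.]\setcounter{enumi}{3}
\item \textbf{Locality.} For finite $s$, the triple $(\cE_{<s},D^s,\wt D^s)$ is independent of $\cE_{\ge s}$, and its law is invariant under translations by $s\Z^d$. For an $r$-cube $Q$ with $r\ge s$, let $\mathcal G_Q^s$ be generated by the edges of $\cE_{<s}$ with an endpoint in $3Q$, by the functions $D^s(x,\cdot)\wedge D^s(x,(3Q)^c)$ for $x\in Q$, and by the same functions for $\wt D$. The $\mathcal G_Q^s$ are independent for cubes at mutual distance at least $100r$.
\end{enumerate}
\end{defn}

We record some consequences. By III, the members of a pair are bi-Lipschitz equivalent, with constant $C_0^2$ at every cutoff. Also
\begin{equation}\label{eq-diam}
\diam_{D^s}(Q)\le C_0r^\theta W_Q\qquad\text{for every $r$-cube $Q$ and }s\ge\sqrt d\,r .
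\end{equation}
By III and Fatou's lemma, Theorem~\ref{thm-input}(ii) shows that $D(x,y)>0$ a.s.\ for fixed $x\ne y$, and \eqref{eq-set} shows that $D$-balls are bounded. So only finitely many routes are relevant in II, and optimal routes exist.

Finally, suppose $X_Q$ is determined by $\mathcal G^s_Q$ and the edges of $\cE_{\ge s}$ with an endpoint in $3Q$. Then $(X_Q)$ is decoupled. To see this, apply H\"older's inequality conditionally on $\cE_{\ge s}$, and then Finner's inequality.

For $n\in2^\Z$ large, let $g_n^s(x,y):=n^{-\theta}d_G^{sn}(nx,ny)$. We regard this as coupled with the Poisson process $\cE/n$.

\begin{lem}\label{lem-admissible}
Let $r_k,r_k'\to0$ and $n_k\to\infty$. The pairs $(d_{r_k},d_{r'_k})$, together with $\cE$, have subsequential limits in law for local uniform convergence. So do the pairs $(d_{r_k},g_{n_k})$, with $d_{r_k}$ built from $\cE/n_k$. Every such limit is an admissible pair.
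\end{lem}

\begin{proof}
Fix $K$, let $\ep\le r$, and take $\sigma=\log^2(1/r)$. Apply Lemma~\ref{lem-volume} to paths in $H_\ep$. Apply Lemma~\ref{lem-weights} to the internal $H_\ep$-diameters of the $r$-cubes along paths in $H_r$. We find that for small $r$, with probability at least $1-C_Kr$, on $\Lambda_K\times\Lambda_K$ and for all $s\ge\sqrt d\,r$,
\begin{equation}\label{eq-two-scale}
d_r^s\le Cd_\ep^s+r^{\theta/2}\qquad\text{and}\qquad d_\ep^s\le Cd_r^s+r^{\theta/2}.
\end{equation}
Since $d_r^s(x,y)\le r^\theta$ when $|x-y|<r$, this gives asymptotic equicontinuity, and hence tightness with continuous limits. Passing to the limit in \eqref{eq-two-scale} by (L) and applying Borel--Cantelli gives III. By \eqref{eq-set}, geodesics between points of $\Lambda_K$ stay in a bounded set with probability close to $1$. So I, II and IV pass to the limit from the graphs.

For $g_n$, assertion 1 of Proposition~\ref{prop-compare} gives $g_n^s\le Cd^s_{1/n}+o(1)$ locally uniformly, hence tightness. Geodesics of $G$ are also confined. Indeed, with probability close to $1$ no edge joins $\Lambda_{K'n}$ to the complement of $\Lambda_{K''n}$ when $K''\gg K'$. Assertion 2, applied to a geodesic stopped when it leaves $\Lambda_{K'n}$, then produces a path in $H_1$ which is unlikely for large $K'$ by \eqref{eq-set}. Assertion 2 now gives $d^s_{1/n}\le Cg_n^s+o(1)$, so III follows from \eqref{eq-two-scale}.

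By assertion 3, each vertex of a macroscopic geodesic is within $o(n^\theta)$ steps and Euclidean distance $o(n)$ of a backbone vertex. This gives I. For II, assertion 1 shows that the endpoints of each macroscopic edge of $\cE$ are at $g_n$-distance $o(1)$. Conversely, we can cut a geodesic at its macroscopic edges, of which there are a tight number, and replace them by their partners.

Assertion 3 also shows that, up to $o(1)$, the functions in IV can be computed from the paths of $G^{sn}$ in $n\cdot7Q$. With high probability, the backbone in $n\cdot7Q$ is determined by $G^R$ in $n\cdot9Q$. So IV follows from the last sentence of Proposition~\ref{prop-compare}.
\end{proof}

The main result of this section is the following.

\begin{prop}\label{prop-unique}
For every admissible pair there is a deterministic $\fc>0$ such that a.s.\ $\wt D^s=\fc D^s$ for all $s$.
\end{prop}

\subsection{Covering a geodesic}

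Fix a small $\delta\in2^\Z$. An $r$-cube $Q$ is \emph{sealed} for $D$ if $D^{\delta r}(Q,(3Q)^c)>r^\theta$.

\begin{lem}\label{lem-sealed}
The probability that $Q$ is sealed tends to $1$ as $\delta\to0$, uniformly in $r$ and $Q$.
\end{lem}

\begin{proof}
For $\ep\le\delta r$, a path in $H_\ep^{\delta r}$ from $Q$ to $(3Q)^c$ meets at least $c/\delta$ cubes of side $\delta r$. Apply Lemma~\ref{lem-volume} at this scale, with $\sigma=\log^2(1/\delta)$ and a union bound over the starting cube. With probability $1-o_\delta(1)$, all such paths have $d_\ep$-length at least $c\delta^{\theta-1}r^\theta$. With at least the same probability this holds for infinitely many $\ep$. Since $\theta<1$, III concludes the proof.
\end{proof}

Fix points $x,y$ and a cutoff $s_0\le\infty$, and put $T=D^{s_0}(x,y)$. A \emph{geodesic chain with step $t$} is a sequence $x=x_0,\dots,x_k=y$ with $D^{s_0}(x_i,x_j)=|i-j|t$. By I, such chains exist whenever $T/t$ is a power of $2$ which is at least $1$. In particular, if $T>0$ and $\tau>0$, then for small $r$ we can take $t\in[\tau r^\theta/2,\tau r^\theta]$.

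\begin{lem}\label{lem-cover}
There is a constant $C_1$, and for each $\kappa>0$ there is $\fp>0$, such that the following holds. Suppose that for each $r$ in a sequence tending to $0$ we have a decoupled set of bad $r$-cubes, each bad with probability at most $\fp$. With high probability, every geodesic chain with step $t\le r^\theta$ has these properties.
\begin{enumerate}[(a)]
\item Its points lie in an $H_r$-connected set $A$ of cubes with $r^\theta|A|\le C_1T+o(1)$.
\item $t\cdot\#\{j:x_j\text{ is in a bad cube}\}\le\kappa T+o(1)$.
\item $r^\theta\cdot\#\{j:x_j\text{ is in a sealed cube and }D^{\delta r}(x_j,x_{j+1})>t\}\le C(\delta)T+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\sigma=\log(1/r)$. With high probability, Lemma~\ref{lem-volume} holds for $H_\ep$ at scale $r$ for infinitely many $\ep$. For such an $\ep$, join consecutive points of the chain by geodesics of $H_\ep$. By III, their union has at most $\ep^{-\theta}(C_0T+o_\ep(1))$ vertices. This gives (a).

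By \eqref{eq-diam}, the number of chain points in a cube $Q$ is at most $1+C_0r^\theta W_Q/t$. So (b) follows from (a) and Lemma~\ref{lem-bad}.

Let $j$ be counted in (c), with $x_j\in Q$. By II, some edge of $\cE_{\ge\delta r}$ has an endpoint within $D^{\delta r}$-distance $t$ of $x_j$. As $Q$ is sealed, this endpoint is in $3Q$. Each endpoint arises from at most three values of $j$. Now apply Lemma~\ref{lem-weights} to the number of endpoints of edges of $\cE_{\geq\delta r}$ in $3Q$.
\end{proof}

\subsection{The optimal bi-Lipschitz constants agree}

Let $c_*$ be the largest and $C_*$ the smallest deterministic constant such that a.s.\ $c_*D\le\wt D\le C_*D$ everywhere. Suppose, for a contradiction, that $c_*<C_*$, and fix $c'\in(c_*,C_*)$.

Let $\tau_1\le1/(2C_0^2)$. Call an $r$-cube $Q$ a \emph{shortcut cube} if it is sealed for both metrics and there are $z\in Q$ and $z'$ with
\begin{equation}\label{eq-shortcut}
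\tau_1r^\theta/2\le\wt D^{\delta r}(z,z')\le\tau_1r^\theta\qquad\text{and}\qquad\wt D^{\delta r}(z,z')\le c'D^{\delta r}(z,z').
\end{equation}
Then $D^{\delta r}(z,z')\le r^\theta/2$ and $z'\in3Q$. So this event belongs to $\mathcal G_Q^{\delta r}$.

\begin{lem}\label{lem-shortcut}
One can choose $\delta,\tau_1,\fp_1>0$ so that for all small $r$, each $r$-cube is a shortcut cube with probability at least $\fp_1$.
\end{lem}

\begin{proof}
Choose $\kappa$ with $1/c'+2\kappa/c_*<1/c_*$, and let $\fp$ be given by Lemma~\ref{lem-cover} for $\wt D$. Choose $\delta$ so that cubes are sealed for both metrics with probability at least $1-\fp/2$. Choose $\tau_1$ with $C(\delta)\tau_1\le\kappa$, and let $\fp_1=\fp/2$.

Suppose the claim fails along a sequence $r\to0$. By IV, it then fails for all cubes of these sizes. Declare a cube bad if it is a shortcut cube or is not sealed for both metrics. Take a geodesic chain for $\wt D$ between fixed points $x,y$, with step $t\in[\tau_1r^\theta/2,\tau_1r^\theta]$. The steps counted in (b) or (c) of Lemma~\ref{lem-cover} have total length at most $2\kappa\wt D(x,y)+o(1)$, and each has $D$-length at most $t/c_*$. For every other step, \eqref{eq-shortcut} fails, so $D(x_j,x_{j+1})\le t/c'$. Hence a.s.
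\[
D(x,y)\le(1/c'+2\kappa/c_*)\wt D(x,y).
\]
By continuity this holds for all $x,y$ at once, contrary to the choice of $c_*$.
\end{proof}

Call a shortcut cube \emph{isolated} if no edge of $\cE_{\ge\delta r}$ has an endpoint in $3Q$. By IV, each small cube is an isolated shortcut cube with probability at least some $\fp_2>0$, and the set of such cubes is decoupled. For such a cube, II gives $D(Q,(3Q)^c)>r^\theta$ and $D(z,z')=D^{\delta r}(z,z')$. Therefore
\begin{equation}\label{eq-deficit}
D(z,z')\le r^\theta/2\qquad\text{and}\qquad C_*D(z,z')-\wt D(z,z')\ge\eta_1r^\theta,\qquad\eta_1:=\frac{(C_*-c')\tau_1}{2c'} .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop-unique}]
Fix $x\ne y$ and put $T=D(x,y)$ and $\Gamma=C_*D(x,y)-\wt D(x,y)\ge0$. We will show that a.s.\ $\Gamma\ge cT$, with $c>0$ independent of $x$ and $y$. By continuity, this contradicts the choice of $C_*$.

\medskip\noindent\emph{Step 1: good cubes.} Let $\tau=1\wedge1/(16C_1)$, and let $\fp$ be given by Lemma~\ref{lem-cover} with $\kappa=1/4$. For an $r$-cube $Q$, consider three smaller scales $r_1\gg r_2\gg r_3$, each a fixed multiple of $r$. Write $\omega=\tau r^\theta/100$. Say that $Q$ is \emph{good} if the following hold.
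\begin{enumerate}[(i)]
\item Each $r_1$-cube $Q_1\subset Q$ has $C_0r_1^\theta W_{Q_1}\le\omega$.
\item Each $r_1$-cube in $Q$ contains $3Q_2$ for some isolated shortcut cube $Q_2$ of side $r_2$.
\item Each $r_3$-cube $Q_3\subset Q$ has $C_0r_3^\theta W_{Q_3}\le(1\wedge\eta_1)r_2^\theta/(8+8C_*)$.
\end{enumerate}
By \eqref{eq-diam}, (i) and (iii) bound diameters for both metrics. Choosing $r_1/r$, $r_2/r_1$ and $r_3/r_2$ small in turn, we can make $Q$ good with probability at least $1-\fp$ for all small $r$. For (ii), we use that by decoupling, $k$ given cubes all fail to be isolated shortcut cubes with probability at most $(1-\fp_2)^{k/M}$. The set of good cubes is decoupled. A good cube has diameter at most $Cr^\theta$ for both metrics.

Call a good cube \emph{usable} if it contains points $u,w,v$ with
\[
D(x,u)+D(u,w)+D(w,v)+D(v,y)=T,\qquad D(u,w)\wedge D(w,v)\ge\tau r^\theta .
\]
Take a geodesic chain for $D$ with step in $[\tau r^\theta/2,\tau r^\theta]$. A good cube which contains five of its points is usable. By Lemma~\ref{lem-cover}(a) and (b), the bad cubes and the good cubes with at most four chain points account for length at most $T/2+o(1)$. Each usable cube accounts for length at most $Cr^\theta$. So with high probability the number $N_r$ of usable cubes satisfies
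\begin{equation}\label{eq-usable}
r^\theta N_r\ge cT-o(1).
\end{equation}

\noindent\emph{Step 2: forced pairs.} View $D$ and $\wt D$ as the gluings of $D^{r_1}$ and $\wt D^{r_1}$ along $\cE_{\ge r_1}$. Call an ordered pair $(e_1,e_2)$ of edges of $\cE_{\ge r_1}$ \emph{forced} if every optimal route for $D$ from $x$ to $y$ uses $e_1$ and then $e_2$ consecutively, and the segment $(\hat z,\hat z')$ between them satisfies
\[
C_*D(\hat z,\hat z')-\wt D(\hat z,\hat z')\ge\eta_1r_2^\theta/2 .
\]
Let $Z$ be the number of forced pairs. They correspond to distinct segments of any one optimal route. Summing $\wt D\le C_*D$ over the segments of this route gives
\begin{equation}\label{eq-gain}
\Gamma\ge\eta_1r_2^\theta Z/2\ge cr^\theta Z .
\end{equation}

\noindent\emph{Step 3: creating a forced pair.} Let $Q$ be usable. Let $Q_2$ be as in (ii) for the $r_1$-cube containing $w$, and let $z,z'$ satisfy \eqref{eq-deficit} at scale $r_2$. Choose any $\hat u,\hat v$ in the $r_1$-cubes of $u,v$, and any $\hat z,\hat z'$ in the $r_3$-cubes of $z,z'$. Add the two edges $e_1=\{\hat u,\hat z\}$ and $e_2=\{\hat z',\hat v\}$. By (i), the $r_1$-cube of $w$ is neither equal to nor touching that of $u$ or $v$. So the new edges have lengths in $[r_1,\sqrt d\,r]$.

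We claim that $(e_1,e_2)$ is forced in the new configuration. In this paragraph $D$ denotes the old metric. Let $T_0=D(x,u)+D(v,y)$. Traveling through $\hat u,\hat z,\hat z',\hat v$ costs at most $T_0+3\omega$. A route without new edges costs at least $T\ge T_0+200\omega$. A route which enters its first new edge at a point other than $\hat u$, or leaves its last new edge at a point other than $\hat v$, costs at least $T_0+98\omega$. So every optimal route crosses $e_1$ from $\hat u$ to $\hat z$, and later crosses $e_2$ from $\hat z'$ to $\hat v$. In between, it has cost $D(\hat z,\hat z')$, which is therefore also the new distance between these points. This cost is less than $r_2^\theta$ by (iii) and \eqref{eq-deficit}. As $Q_2$ is isolated and sealed, no edge of $\cE_{\geq r_1}$ is used in between. Adding edges can only decrease $\wt D$, so the claim follows from (iii) and \eqref{eq-deficit}.

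The pairs $(e_1,e_2)$ so obtained have measure at least a constant $c>0$ under the square of the intensity measure. Different usable cubes give disjoint sets of pairs. Since both new edges lie in $Q$, adding them changes $T$ and $\Gamma$ by at most $Cr^\theta$.

\medskip\noindent\emph{Step 4: the Mecke formula.} Let $\Phi\ge0$ be continuous and compactly supported on $\R^2$. The Poisson process $\cE_{\ge r_1}$ is independent of $(D^{r_1},\wt D^{r_1})$. By the Mecke formula for pairs of points \cite[Theorem 4.4]{LP} and Step 3,
\[
\E[\Phi(T,\Gamma)Z]\ge c\,\E\bigl[(\Phi(T,\Gamma)-o(1))_+N_r\bigr],
\]
where $o(1)$ is the modulus of continuity of $\Phi$ at scale $Cr^\theta$. Combine this with \eqref{eq-usable} and \eqref{eq-gain} and let $r\to0$. We obtain
\[
\E[\Phi(T,\Gamma)\Gamma]\ge c\,\E[\Phi(T,\Gamma)T],
\]
where $c$ does not depend on $\Phi$, $x$ or $y$. Hence $\Gamma\ge cT$ a.s., which is the desired contradiction. Thus $\wt D=\fc D$ with $\fc=c_*=C_*$.

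\medskip\noindent\emph{Step 5: finite cutoffs.} The event that no edge of $\cE_{\ge s}$ has an endpoint in $\Lambda_K$ has positive probability and is independent of $(D^s,\wt D^s)$. On this event, $D(x,y)=D^s(x,y)$ whenever $D^s(x,y)<D^s(x,\Lambda_K^c)$, and likewise for $\wt D$. So $\wt D^s(x,y)=\fc D^s(x,y)$ a.s.\ when both of these inequalities hold. Let $K\to\infty$.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{The limiting metric and similarities}

Choose a sequence $r_k\to0$ along which the families $(d^s_{r_k})_s$ converge in law. By Lemma~\ref{lem-admissible} and Proposition~\ref{prop-unique}, any joint limit along two subsequences consists of two proportional families. They have the same law, so they are equal. Hence $d^s_{r_k}$ is Cauchy in probability. Its limit $D^s=D^s_\cE$ is an admissible family and a measurable function of $\cE_{<s}$.

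By gluing, the convergence and properties I--III extend to all real cutoffs $s>0$. For open $V$, the function $D^s(x,\cdot)\wedge D^s(x,V^c)$ is determined by the edges of $\cE_{<s}$ within distance $2s$ of $V$, since this is true before the limit. For now, $D$ depends on the chosen sequence through a constant factor.

\begin{lem}\label{lem-similar}
Let $\psi$ be a similarity of $\R^d$ with ratio $\lambda$. For each $s$, a.s.\ $D^{\lambda s}_{\psi\cE}(\psi\cdot,\psi\cdot)=\lambda^\theta D^s_\cE$.
\end{lem}

\begin{proof}
For translations by dyadic rational vectors, this holds by construction. By (L), it extends to all translations.

For general $\psi$, the left side defines a family which satisfies I and II. It also satisfies III, since each cube of one grid meets a bounded number of cubes of the transformed grid of comparable size. More precisely, it lies between $C^{-1}\lambda^\theta D^s_\cE$ and $C\lambda^\theta D_\cE^s$, with $C$ independent of $\psi$. Both families are local, translation covariant functions of $\cE$, so they satisfy IV. By Proposition~\ref{prop-unique}, the left side equals $c(\psi)D_\cE^s$ for a constant $c(\psi)$. Then $c(\psi)^k=c(\psi^k)\in[C^{-1}\lambda^{k\theta},C\lambda^{k\theta}]$ for all $k$, so $c(\psi)=\lambda^\theta$.
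\end{proof}

\subsection{The normalization is a pure power}

\begin{proof}[Proof of Theorems~\ref{thm-limit} and~\ref{thm-main}]
\emph{Step 1: subsequences.} Apply Lemma~\ref{lem-admissible} and Proposition~\ref{prop-unique} to $(d_{r_k},g_{n_k})$, and rescale using Lemma~\ref{lem-similar}. Every sequence of powers of $2$ tending to infinity has a subsequence along which, for some constant $\fc\in(0,\infty)$,
\begin{equation}\label{eq-subseq}
n^{-\theta}\sup_{\Lambda_{Kn}\times\Lambda_{Kn}}\bigl|d_G^{sn}-\fc D^{sn}\bigr|\to0\quad\text{in probability, for all }K\text{ and }s .
\end{equation}
Let $\fc_1$ and $\fc_2$ be two constants which arise in this way. We will show that $\fc_1\le\fc_2$. By symmetry, the constant is then unique.

\medskip\noindent\emph{Step 2: a good scale.} Fix $\kappa>0$ and let $\fp$ be as in Lemma~\ref{lem-bad}. Choose $\delta$ so that cubes are sealed for $D$ with probability at least $1-\fp/2$. Let $\eta<\fc_1/2$ be small. Call an $L$-cube $Q$ \emph{fair} if it is sealed, and if every proper path $P'\subset5Q$ in $G^{\delta L}$ from some $u\in Q$ to some $v$, with $|P'|\le\fc_1L^\theta/2$, satisfies
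\begin{equation}\label{eq-fair}
\fc_1D^{\delta L}(u,v)\le|P'|+\eta L^\theta .
\end{equation}
Since $Q$ is sealed, \eqref{eq-fair} implies that no proper path in $G^{\delta L}$ of this length leaves $3Q$ from $Q$. So \eqref{eq-fair} holds without the restriction to $5Q$. The right side of \eqref{eq-fair} is less than $\fc_1L^\theta$, so fairness depends only on edges with an endpoint near $Q$. The set of fair cubes is thus decoupled.

If $L$ is large and belongs to the subsequence for $\fc_1$, then cubes are fair with probability at least $1-\fp$. Indeed, for paths of diameter $o(L)$, \eqref{eq-fair} follows from the continuity of $D^{\delta}$ and scaling. For the other paths, assertion 3 of Proposition~\ref{prop-compare} lets us move both endpoints to the backbone, and then \eqref{eq-subseq} applies. Fix such an $L$.

\medskip\noindent\emph{Step 3: decomposing a geodesic.} Let $n\to\infty$ and let $P$ be a geodesic of $G$ from $\pi(0)$ to $\pi(ne_1)$. As in Lemma~\ref{lem-admissible}, we may assume that $P\subset\Lambda_{Kn}$, at the cost of an event of probability $o_K(1)$. Let $S$ be given by assertion 2 of Proposition~\ref{prop-compare}. By Lemma~\ref{lem-volume}, with high probability,
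\[
|S|\le C|P|+o(n^\theta)\qquad\text{and}\qquad L^\theta|S^{(L)}|\le C|P|+o(n^\theta).
\]
Call an edge of $P$ \emph{long} if its length is at least $\delta L$. By Lemma~\ref{lem-weights}, $P$ has at most $C(\delta)L^{-\theta}|P|+o(n^\theta)$ long edges.

We move along $P$ by the following rule, where $Q$ is the $L$-cube containing the current vertex. If the next edge is long, cross it. Otherwise, if $Q$ is fair, follow $P$ for $\lfloor\fc_1L^\theta/2\rfloor$ steps, stopping earlier at a long edge or at the end of $P$. If $Q$ is not fair, go to the last vertex of $P$ in $Q$, and take one more step unless the next edge is long. We bound the $D$-distances covered by the three kinds of move.

The number of moves from fair cubes is at most $C(\delta)L^{-\theta}|P|+o(n^\theta)$. By \eqref{eq-fair}, they cover a distance at most $\fc_1^{-1}(1+C(\delta)\eta)|P|+o(n^\theta)$.

The last rule is used at most once for each unfair cube, and it ends in $3Q$. By \eqref{eq-diam} and Lemma~\ref{lem-bad}, these moves cover a distance at most $C\kappa|P|+o(n^\theta)$.

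Consider a long edge of class $\ell$ starting in an $\ell$-cube $Q'$. If $Q'$ is not defective, then $D$ vanishes across its partner, so the distance between its endpoints is at most the sum of the $D$-diameters of two cells. In any case it is at most the $D$-diameter of $5Q'$. By \eqref{eq-diam}, all such edges together cover a distance at most
\[
w'_{Q'}:=Cn_{Q'}\Bigl(m^\theta\max_{\text{cells }Q''\subset5Q'}W_{Q''}+\ell^\theta\one_{Q'\text{ defective}}\sum_{\ell\text{-cubes }Q''\subset5Q'}W_{Q''}\Bigr).
\]
These weights satisfy the hypothesis of Lemma~\ref{lem-repair}. So the long edges cover a distance at most $C(\delta L)^{-c}|P|+o(n^\theta)$.

\medskip\noindent\emph{Step 4: conclusion.} Adding the three bounds, we get
\[
\fc_1D(0,ne_1)\le\bigl(1+C\kappa+C(\delta)\eta+C(\delta L)^{-c}\bigr)d_G(0,ne_1)+o(n^\theta).
\]
The parameters were chosen in the order $\kappa,\delta,\eta,L$, so the factor in parentheses can be made arbitrarily close to $1$. Letting $n\to\infty$ along the subsequence for $\fc_2$ gives $\fc_1\le\fc_2$.

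So \eqref{eq-subseq} holds along all powers of $2$, which implies \eqref{eq-main} for all $n$. The convergence in law follows from Lemma~\ref{lem-similar}. So does the last claim of Theorem~\ref{thm-main}, because $\dist_G([x],\pi(x))$ is finite and its law does not depend on $x\in\Z^d$.

Finally, $H_1$ itself satisfies \eqref{eq-kernel} and (A), with $\beta=b$ and $\rho=1$. Hence $d_r$ converges in law as $r\to0$. By Proposition~\ref{prop-unique}, each sequence $r\to0$ has a subsequence along which $(d_r^s)_s$ converges in probability to a multiple of $(D^s)_s$. The multiple is determined by the limiting law, so it is the same for all subsequences. Along $r_k$ it equals $1$. This proves Theorem~\ref{thm-limit}.
\end{proof}

\subsection{M\"obius covariance}

Fix a M\"obius transformation $\phi$. We first compare the two metrics at small scales, as in \cite[Section 2]{GM-conf}. For an $r$-cube $Q$ with center $z$, let
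\[
\widehat D_Q(u,v):=|\phi'(z)|^{-\theta}D_{\phi\cE}^{|\phi'(z)|\delta r}(\phi(u),\phi(v)).
\]

\begin{lem}\label{lem-small-scale}
Fix $\delta$ and a compact set on which $\phi$ is finite. As $r\to0$, $r^{-\theta}\sup_{5Q\times5Q}|\widehat D_Q-D_\cE^{\delta r}|\to0$ in probability, uniformly over the $r$-cubes $Q$ which meet this set.
\end{lem}

\begin{proof}
Consider any sequence of such cubes, with centers $z_k$ and sides $\ep_k\to0$. The M\"obius transformations
\[
\psi_k(w):=\ep_k^{-1}\phi'(z_k)^{-1}\bigl(\phi(z_k+\ep_kw)-\phi(z_k)\bigr)
\]
and their inverses converge to the identity, uniformly on compact sets. By Lemma~\ref{lem-similar}, the quantity in the statement has the law of the supremum over a fixed cube of $|D^\delta_{\psi_k\cE}(\psi_k\cdot,\psi_k\cdot)-D_\cE^\delta|$. Now $\psi_k\cE\to\cE$ a.s.\ in the vague topology, and $\psi_k\cE$ has the law of $\cE$. So $D^\delta_{\psi_k\cE}\to D^\delta_\cE$ in probability by (L), and the lemma follows from the continuity of $D_\cE^\delta$.
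\end{proof}

\begin{lem}\label{lem-link}
Let $B$ be an open ball on whose closure $\phi$ is finite, and let $\lambda=\sup_B|\phi'|$. Let $s,\wt s\in2^\Z$ satisfy $\wt s\ge\lambda s$. Almost surely, whenever $D_\cE^s(u,v)<D_\cE^s(u,B^c)$,
\[
D^{\wt s}_{\phi\cE}(\phi(u),\phi(v))\le\lambda^\theta D_\cE^s(u,v).
\]
\end{lem}

\begin{proof}
By continuity we may fix $u$ and $v$. Let $T=D^s_\cE(u,v)$ and take a geodesic chain for $D^s_\cE$ with step $t\in[\tau r^\theta/2,\tau r^\theta]$. Its points stay at $D^s_\cE$-distance at least $D_\cE^s(u,B^c)-T>0$ from $B^c$.

We begin with a crude bound. By III, consecutive points are joined by paths in $H_\ep^s$ of $d_\ep$-length at most $2C_0t$ when $\ep$ is small. For small $r$, III also shows that these paths stay in a compact subset of $B$. The image of an $\ep$-cube in $B$ meets a bounded number of $\ep$-cubes, and the images of the edges used are shorter than $\wt s$. Applying III to $\phi\cE$, we find a deterministic $C_B$ such that
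\begin{equation}\label{eq-crude}
D^{\wt s}_{\phi\cE}(\phi(x_j),\phi(x_{j+1}))\le C_Bt .
\end{equation}

Now fix $\kappa\in(0,1)$ and let $\fp$ be as in Lemma~\ref{lem-cover}. Choose $\delta$ so that cubes are sealed with probability at least $1-\fp/2$, and $\tau\le1/8$ with $C(\delta)\tau\le\kappa$. Declare an $r$-cube $Q\subset B$ bad unless it is sealed, $\widehat D_Q(Q,(3Q)^c)>r^\theta/2$, and
\[
\widehat D_Q(z,z')\le D_\cE^{\delta r}(z,z')+\kappa\tau r^\theta/2\qquad\text{whenever }z\in Q\text{ and }D^{\delta r}_\cE(z,z')\le\tau r^\theta .
\]
For small $r$ this event is determined by the edges within $9Q$. By Lemma~\ref{lem-small-scale}, it has probability at most $\fp$.

The steps counted in (b) or (c) of Lemma~\ref{lem-cover} have total length at most $2\kappa T+o(1)$. For these we use \eqref{eq-crude}. For every other step, the left side of \eqref{eq-crude} is at most $\lambda^\theta(1+\kappa)t$. Summing, and letting $r\to0$ and then $\kappa\to0$, proves the lemma.
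\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mobius}]
Assume that Lemma~\ref{lem-link} holds for all balls with rational center and radius and all cutoffs, both for $(\phi,\cE)$ and for $(\phi^{-1},\phi\cE)$. By Lemma~\ref{lem-sealed}, the following also holds a.s.\ for both processes. For each compact set and each radius $\ep>0$, there are $s_0,t_0>0$ such that for all $s\le s_0$ and all $u$ in the set, the $D^s$-distance from $u$ to the complement of the ball of radius $\ep$ around $u$ is at least $t_0$.

Take a sequence of links for $\cE$ from $x$ to $y$ in $U$. By II and I, we can subdivide each link into pairs with an arbitrarily small cutoff and arbitrarily small lengths, joined by edges of $\cE$. This does not change the total length, and all the new points lie in the ball of the original link. By the preceding paragraph, we can arrange that the new pairs are links in arbitrarily small rational balls. Lemma~\ref{lem-link} and the preceding paragraph then show that their images are links for $\phi\cE$ in small balls in $\phi(U)$. By the continuity of $|\phi'|$, the total length of the images is at most the original cost for the weight $|\phi'|^\theta$, plus an arbitrarily small error. Hence
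\[
D_{\phi\cE}(\phi(x),\phi(y);\phi(U))\le(|\phi'|^\theta\cdot D_\cE)(x,y;U).
\]
For the opposite inequality, subdivide a sequence of links for $\phi\cE$ in the same way and apply Lemma~\ref{lem-link} to $\phi^{-1}$. On small balls, the factor $|(\phi^{-1})'|^\theta$ from that lemma cancels the weight $|\phi'|^\theta$, up to a factor tending to $1$.
\end{proof}

\end{document}
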